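\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ex}{\mathsf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Sum-of-Squares Refutation for Random Fermionic Hamiltonians\\ at Every Even Degree and Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every even $q\ge4$ and every density, constant-degree Sum-of-Squares certifies that a random degree-$q$
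Hamiltonian with $m$ terms on $n$ Majorana operators has norm at most $(1+o(1))\sqrt{nm/q}$.
Hastings and O'Donnell asked whether constant-degree Sum-of-Squares is strongly fooled by the SYK model of degree $6$.
Our result shows that it is not, at degree $6$ or at any higher even degree.
For an arbitrary hypergraph with random signs, we obtain strong refutation from $n^{\lceil q/4\rceil+\eps}$ terms.
When $4$ divides $q$, this exponent is optimal and is half the classical one.
The main tool is a deterministic Khintchine-type inequality for odd fermionic polynomials with matrix coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}

A fermionic Hamiltonian of degree $q$ is an operator $H=\sum_{|S|=q}J_S\Gamma_S$, where $\Gamma_S$ is the Hermitian
product of the Majorana operators $\gamma_i$, $i\in S\subseteq[n]$. It can be read as a weighted $q$-XOR instance whose
variables anticommute. When the $J_S$ are independent standard Gaussians, $H$ is the Sachdev--Ye--Kitaev (SYK) model
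\cite{SY93,Kit15}. Throughout, $q$ is fixed and $m$ is the (expected) number of terms, so $m=\binom nq$ for SYK.

The norm of the SYK Hamiltonian is now well understood. Feng, Tian, and Wei \cite{FTW19} proved the upper bound
$O(\sqrt{nm})$. Lower bounds of the same order are due to Hastings and O'Donnell \cite{HO22} for $q=4$, and to
\cite{ACKK25,BCD24} for larger even $q$. Basu, Kothari, and Midha \cite{BKM26} found the leading constant for large $q$,
and their results extend to sparse SYK. For fixed even $q\ge4$, He \cite{He26} proved that $\lambda_{\max}(H)/\sqrt{nm}$
converges to a constant $\kappa_q$ with $\sqrt{2q/(q+1)}\le q\kappa_q\le\sqrt2$.

Much less has been published on \emph{refutation}, the task of certifying such an upper bound for a given instance.
For $q=4$, Hastings and O'Donnell showed that the degree-$8$ Sum-of-Squares (SoS) relaxation certifies
$\sqrt{1+\sqrt6}\cdot\sqrt{nm}$. For even $q\ge6$, flattening the coefficients into a matrix certifies
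$O(n^{q/4}\sqrt m)$, exactly as for commuting variables, and we know of no better published certificate.
Among related works, Herasymenko, Stroeks, Helsen, and Terhal \cite{HSHT23} approximate sparse fermionic Hamiltonians
by Gaussian states, and Kocurek \cite{Koc26} refutes semirandom XOR Hamiltonians on qubits.

Hastings and O'Donnell raised the possibility that $q=4$ is special. Their list of open problems includes the following.
\begin{quote}
For SYK of degree $6$, can one show that constant-degree SOS is strongly fooled (i.e., degree-$k$ SOS fails to certify
an $O(\sqrt n)$ upper bound, for any constant $k$)?
\end{quote}
Their normalization divides $H$ by $\sqrt m$. They also ask about sparse and deterministic variants of the model.
We treat the dense and sparse models together:
\begin{enumerate}
\item Each $q$-subset of $[n]$ is present independently with probability $m/\binom nq$.
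\item Each present set gets an independent coefficient from a fixed symmetric subgaussian law of variance $1$, such as
a Gaussian or a random sign.
\end{enumerate}

The answer to the question is no, and the same holds at every even degree and every density.

\begin{theorem}\label{thm:main}
For every even $q\ge4$ there is a constant $D$ with the following property. For every $m=m(n)\le\binom nq$ that tends to
infinity, with high probability over the instance, degree-$D$ SoS certifies
\[ \norm H\le(1+o(1))\sqrt{nm/q}\,. \]
\end{theorem}

For SYK, this is within a factor $\sqrt{(q+1)/2}+o(1)$ of the true norm, by \cite{He26}.
Nothing similar holds for commuting variables. There, constant-degree SoS cannot even improve on the trivial bound $m$
for random $q$-XOR when $m\le n^{q/2-\eps}$ \cite{Gri01,Sch08,KMOW17}.

Theorem~\ref{thm:main} needs the hypergraph to be random, because a fermionic Hamiltonian of degree $q$ can encode a
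classical instance of arity $q/2$. When $4$ divides $q$, that encoding already gives the worst threshold.

\begin{theorem}\label{thm:semirandom}
Fix an even $q\ge4$ and $\eps>0$. There is a constant $D$ such that, for every $q$-uniform hypergraph with $m$ edges,
with high probability over uniformly random signs $J_S$ on its edges, degree-$D$ SoS certifies
\[ \norm H\le n^{\eps}\sqrt{m\,n^{\lceil q/4\rceil}}\,. \]
Conversely, for $q\ge6$ and small $\eps$ there are hypergraphs with $\Theta(n^{q/4-\eps})$ edges on which, with high
probability, constant-degree SoS certifies no bound below $m$.
\end{theorem}

The method also gives a bound that involves no randomness. View $J$ as an antisymmetric tensor with $q$ indices.

\begin{theorem}\label{thm:flat}
Fix $q\ge2$ and $\eps>0$. There are constants $C,D$ with the following property. Suppose that for every $k$, the
$n^k\times n^{q-k}$ flattening of $J$ has spectral norm at most $n^{\max(k,q-k)/2}$. Then degree-$D$ SoS certifies
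$\norm H\le Cn^{(q+1)/2+\eps}$ if $q$ is even, and $\norm H\le Cn^{q/2+\eps}$ if $q$ is odd.
\end{theorem}

Random sign tensors satisfy this hypothesis up to a constant factor.
Our proofs do not give an explicit value of $D$. They also leave an $n^\eps$ loss for odd $q$, and a gap of $1/2$ between
the two exponents of Theorem~\ref{thm:semirandom} when $q\equiv2\pmod4$.

\subsection{Proof Overview}

Our first step has a parallel in the refutation of random quantum $3$-SAT by Chan and Xu \cite{CX26}. They observe that two
constraints meeting in exactly one site, a \emph{bow-tie}, need not commute. The square of the sum of their top-degree
parts is then smaller than it could be classically, and SoS can use this to pass a classical barrier.
For fermions the effect is exact: two even terms that share exactly one Majorana operator anticommute.

\paragraph{Cancelling Bow-Ties}
Let $V_i$ be the sum of the terms of $H$ that contain $\gamma_i$. By Cauchy--Schwarz, $q^2H^2\preceq n\sum_iV_i^2$.
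On the right all bow-ties cancel, leaving the diagonal terms and the pairs that share at least two indices.
This is in essence how \cite{HO22} treat $q=4$. For $m\le n^{2-\Omega(1)}$ the remaining pairs are few, and the theorem is
elementary. For $q\ge6$ and large $m$, bounding them by a flattening loses a polynomial factor.
So we need a way to use the cancellation repeatedly.

\paragraph{Odd Polynomials with Matrix Coefficients}
A flattening bound turns the indices of the coefficient tensor into row or column indices one at a time, and each step
costs a factor $n$ in the squared norm. Our key lemma says that the step is \emph{free} when the number of remaining
fermionic indices is odd. In return, an adversary chooses which index moves and to which side.

The lemma has the form of the noncommutative Khintchine inequality \cite{LP91}, with Majorana monomials in place of
random signs. Iterating that inequality is a standard way to bound matrix chaoses \cite{HP93,BLNV25}.
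Our version has no randomness to average over. Instead we use the fact that $\Tr T^{2\ell}=0$ for a matrix $T$ whose
entries anticommute exactly, as in Rosset's proof of the Amitsur--Levitzki identity \cite{Ros76}.
For Majorana monomials, this identity fails only through pairs of factors that share an index.
These pairs play the role of Gaussian pairings, and they force the norm down.

\paragraph{The Flattening Game}
The two kinds of step alternate, which gives a game. We pay for half of the indices and the adversary places the others.
For dense SYK, we answer each of the adversary's moves on the opposite side. After $q/2$ payments we reach a flattening
with at most $n^{q/2+1}$ rows and columns, so $\norm H^2\le n^{q+1+\eps}$.
To remove the factor $n^\eps$, we play the game on the pairs left over from the first step, where there is
polynomial room to spare. For sparse instances we stop early, once the row and column indices nearly determine a term.

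\paragraph{Organization}
Section~\ref{sec:prelim} sets up SoS bounds for matrix polynomials. Section~\ref{sec:main} derives
Theorem~\ref{thm:main} from the results of the later sections. Section~\ref{sec:odd} proves the key lemma.
Section~\ref{sec:game} analyzes the game and proves Theorem~\ref{thm:flat}.
Section~\ref{sec:semirandom} proves Theorem~\ref{thm:semirandom}, and Section~\ref{sec:conc} contains the concentration bounds.

\section{Preliminaries}\label{sec:prelim}

We write $x^+=\max(x,0)$ and $\Lambda=(\log n)^{20}$. Implicit constants may depend on $q$ and on the law of the coefficients.

\subsection{Majorana Operators}

The operators $\gamma_1,\dots,\gamma_n$ are Hermitian, square to $I$, and anticommute in pairs.
For a tuple $s$ of distinct indices, let $\gamma_s=\gamma_{s_1}\gamma_{s_2}\cdots$. Two such monomials satisfy
\begin{equation}\label{eq:comm}
\gamma_s\gamma_{s'}=(-1)^{|s||s'|-|s\cap s'|}\,\gamma_{s'}\gamma_s\,.
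\end{equation}
For a $q$-set $S$ listed in increasing order, $\Gamma_S=\mathrm i^{\binom q2}\gamma_S$ is a Hermitian unitary.
We extend $J$ to an antisymmetric tensor, so that $J_S\Gamma_S=\mathrm i^{\binom q2}J_s\gamma_s$ for every ordering $s$ of $S$.

\subsection{Sum-of-Squares}

A \emph{matrix polynomial} is a matrix whose entries are polynomials in the $\gamma_i$.
We write $\Tr$ for the sum of the diagonal entries, which is again a polynomial.

\begin{definition}[SoS Bound]
Write $X\preceq_DY$ if $Y-X=Z^\dagger Z$ for a matrix polynomial $Z$ of degree at most $D/2$, with any number of rows.
Degree-$D$ SoS \emph{certifies} $\norm X\le\lambda$ if $X^\dagger X\preceq_D\lambda^2I$.
\end{definition}

For $1\times1$ matrices this is the notion of SoS in \cite{HO22}. If $X$ is Hermitian, then
\begin{equation}\label{eq:sqrt}
2\lambda(\lambda\mp X)=(\lambda\mp X)^2+(\lambda^2-X^2)\,.
\end{equation}
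So a certificate for $\norm H\le\lambda$ bounds the value of the degree-$D$ semidefinite relaxation, which has size $n^{O(D)}$.

To avoid tracking degrees, we work with exponents. A \emph{family} is a collection of matrix polynomials, each with its
own $n\ge2$, whose degrees are bounded and whose dimensions and coefficients are at most $n^{O(1)}$.
Operations on families are carried out member by member.

\begin{definition}[Exponent]
The exponent $\ex(X)$ of a family is the infimum of all $a$ for which there are constants $C,D$ such that every member
satisfies $X^\dagger X\preceq_DCn^aI$.
\end{definition}

Note that the exponent measures the \emph{squared} norm. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:calculus}
Exponents have the following properties.
\begin{enumerate}[(a)]
\item $\ex(X)<\infty$. A family of scalar matrices with $\norm X^2\le n^{a+o(1)}$ has $\ex(X)\le a$.
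\item $\ex(XY)\le\ex(X)+\ex(Y)$, $\ \ex(X^\dagger)=\ex(X\otimes I)=\ex(X)$, and $\ex(X\oplus Y)=\max(\ex(X),\ex(Y))$.
\item Take members, with the same $n$, of a family of exponent at most $a$. Sums of $O(n^M)$ of them have exponent at most
$a+2M$. Convex combinations have exponent at most $a$.
\item $\ex(X^\dagger X)=2\ex(X)$. Hence $\ex(T^\ell)=\ell\,\ex(T)$ if $T$ is Hermitian and $\ell$ is a power of $2$.
\end{enumerate}
\end{lemma}

\subsection{Tensors and Positions}

A \emph{partite tensor} has a finite set of \emph{legs} $f$, with pairwise disjoint index sets $N_f\subseteq[n]$, and real
entries $A(s)$ for $s\in\prod_fN_f$. For a set $X$ of legs, the \emph{$X$-mass} of $A$ is
$\max_x\sum_{s:\,s_X=x}|A(s)|$.

\begin{definition}[Position]
A position is a pair $(L,R)$ of disjoint sets of legs. The other legs form the set $F$ of \emph{live} legs. Define
\[ A[L,R]=\sum_sA(s)\,\ket{s_L}\bra{s_R}\,\gamma_{s_F}\,, \]
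where the live legs are taken in a fixed order. For a family of tensors with the same legs, let
$\ex_A(L,R)=\ex(A[L,R])$. If no leg is live, $A[L,R]$ is a scalar matrix, called a \emph{flattening}.
\end{definition}

We write $L+f$ for $L\cup\{f\}$. Since $A[L,R]^\dagger=\pm A[R,L]$, the two sides play symmetric roles.

We pass to partite tensors by random coloring. Give each element of $[n]$ one of $k$ colors, independently and uniformly.
A sum over $k$-tuples of distinct indices equals $k^k$ times the expectation of the same sum restricted to tuples whose
$j$-th index has color $j$ for all $j$.

\begin{remark}[Exceptional Colorings]\label{rem:color}
Suppose that each fixed coloring is good with probability $1-n^{-\omega(1)}$ over the instance.
By Markov's inequality, with high probability the bad colorings have total weight $n^{-\omega(1)}$.
In our applications all coefficients are at most $n^{O(1)}$ with high probability. So the bad colorings contribute a
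polynomial whose coefficients have $\ell_1$ norm $n^{-\omega(1)}$, and SoS bounds its norm by that quantity.
By Lemma~\ref{lem:calculus}(c), it then suffices to bound the exponent for good colorings.
\end{remark}

\section{Proof of Main Theorem}\label{sec:main}

We first state the ingredients that are established in later sections. The key lemma, proved in Section~\ref{sec:odd},
makes no assumption on the tensor.

\begin{theorem}[Free Move]\label{thm:odd}
For every family of partite tensors and every position with an odd number of live legs,
\[ \ex_A(L,R)\le\max_{f\ \mathrm{live}}\ \max\{\ex_A(L+f,R),\ \ex_A(L,R+f)\}\,. \]
\end{theorem}

We will apply it to the contraction of two random tensors, each with about $n^\mu$ nonzero entries.
The next definition lists the properties that we need.

\begin{definition}[Regular]\label{def:regular}
Let $\mu\ge2$. A partite tensor $J$ with $q$ legs is \emph{$\mu$-regular} if
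\begin{enumerate}[label=(R\arabic*)]
\item for every set $X$ of legs, the $X$-mass is at most $\Lambda n^{(\mu-|X|)^+}$, and
\item every flattening satisfies $\norm{J[L,R]}^2\le\Lambda n^{(\mu-\min(|L|,|R|))^+}$.
\end{enumerate}
Let $J^1,J^2$ be $\mu$-regular, with legs $F_0\cup F_1$ and $F_0\cup F_2$, and let $A(s,s')=\sum_aJ^1(a,s)J^2(a,s')$ be their
contraction over $F_0$. We require the index sets of all the legs to be disjoint, and write $X_j=X\cap F_j$.
The contraction is \emph{$\mu$-regular} if in addition
\begin{enumerate}[label=(R\arabic*),start=3]
\item for every $X\subseteq F_1\cup F_2$, the $X$-mass of $A$ is at most $\Lambda n^{\rho(X)}$, where
\[ \rho(X)=\max\Big\{2\mu-2-|X|,\ \sum_{j=1,2}(\mu-2-|X_j|)^+\Big\}\,, \]
\item and every flattening satisfies $\norm{A[L,R]}^2\le\Lambda n^{\phi(L,R)}$, where
\[ \phi(L,R)=\max\Big\{2\mu-2-\min(|L|,|R|),\ \sum_{j=1,2}\big(\mu-2-\min(|L_j|,|R_j|)\big)^+\Big\}\,. \]
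\end{enumerate}
\end{definition}

The next two results are proved in Sections~\ref{sec:game} and~\ref{sec:conc}. In both, $q$ and $r=|F_0|$ are even and
$2\le r\le q-2$.

\begin{theorem}\label{thm:pair}
The family of $\mu$-regular contractions satisfies $\ex_A(\emptyset,\emptyset)\le2\mu-\frac12$.
\end{theorem}

\begin{lemma}\label{lem:conc}
Let $\mu\ge2$ and $m\le n^\mu$. Fix disjoint index sets for the legs in $F_0\cup F_1\cup F_2$, and let $J^1,J^2$ be the
corresponding restrictions of the random tensor $J$. Their contraction is $\mu$-regular with probability $1-n^{-\omega(1)}$.
\end{lemma}

\subsection{Cancelling Bow-Ties}

Let $W_r=\sum_{|S\cap S'|=r}J_SJ_{S'}\Gamma_S\Gamma_{S'}$, where the sum is over ordered pairs. This operator is Hermitian.

\begin{lemma}\label{lem:bowtie}
For even $q$,
\[ q^2H^2\ \preceq_{2q}\ n\Big(q\sum_SJ_S^2+\sum_{r=2,4,\dots,q-2}r\,W_r\Big)\,. \]
\end{lemma}

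\begin{proof}
Let $V_i=\sum_{S\ni i}J_S\Gamma_S$. Then $\sum_iV_i=qH$, so
$n\sum_iV_i^2-q^2H^2=\sum_{i<j}(V_i-V_j)^2$. Expanding gives $\sum_iV_i^2=\sum_{r=1}^qr\,W_r$.
For odd $r$, the pairs $(S,S')$ and $(S',S)$ cancel by \eqref{eq:comm}, so $W_r=0$. Finally, $W_q=\sum_SJ_S^2$.
\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sum $\sum_SJ_S^2$ has mean $m$ and variance $O(m)$, so it is $(1+o(1))m$ with high probability.
By Lemma~\ref{lem:bowtie}, it suffices to show that $W_r\preceq_Do(m)$ for each even $r$ with $2\le r\le q-2$.

Suppose first that $m<n^{1.9}$. The coefficients of $W_r$ have expected $\ell_1$ norm $O(m^2/n^r)=O(n^{-0.1}m)$.
By Markov's inequality this norm is at most $n^{-0.05}m$ with high probability.
Every Hermitian unitary monomial $\Gamma$ satisfies $1\mp\Gamma=\frac12(1\mp\Gamma)^2$, so the claim follows.

Now suppose that $m\ge n^{1.9}$. Let $\mu$ be the least multiple of $0.1$ with $\mu\ge2$ and $n^\mu\ge m$.
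Then $n^\mu\le n^{0.1}m$, and $\mu$ takes finitely many values. Write $S=(a,s)$ and $S'=(a,s')$, where $a$ lists the shared
indices. For a constant $c$ that depends only on $q$ and $r$,
\[ W_r=c\sum_{(a,s,s')\text{ distinct}}J_{a,s}J_{a,s'}\,\gamma_s\gamma_{s'}\,. \]
Color $[n]$ at random with $2q-r$ colors. Then $W_r$ is a constant multiple of the average of $A[\emptyset,\emptyset]$, where
$A$ is the contraction determined by the coloring.
By Lemma~\ref{lem:conc}, Theorem~\ref{thm:pair} and Remark~\ref{rem:color}, with high probability
\[ W_r^2\ \preceq_D\ n^{2\mu-0.4}\ \le\ n^{-0.2}m^2\,. \]
Here $D$ depends only on $q$, after taking the maximum over $r$ and $\mu$. By \eqref{eq:sqrt}, $W_r\preceq_Dn^{-0.1}m$.
\end{proof}

\section{Odd Polynomials with Matrix Coefficients}\label{sec:odd}

We prove Theorem~\ref{thm:odd}. Let $F$ be the set of live legs and let $d=|F|$. Throughout this section, $s$ ranges over
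$\prod_{f\in F}N_f$, and we consider matrix polynomials $X=\sum_sB_s\gamma_s$ with scalar matrices $B_s$.

\subsection{Tags and Ties}

To \emph{tag} $X$ at the leg $f$ means to replace every $B_s$ by $\ket{s_f}\otimes B_s$, or to replace every $B_s$ by
$\bra{s_f}\otimes B_s$. The result has the same form, so it can be tagged again.

\begin{lemma}\label{lem:tag}
Tagging does not increase the exponent.
\end{lemma}

\begin{proof}
Write $X=\sum_{u\in N_f}X_u$, where $X_u$ collects the terms with $s_f=u$. For signs $\sigma_u$, the map
$\gamma_u\mapsto\sigma_u\gamma_u$ is a degree-preserving $*$-automorphism. It sends $X$ to $X_\sigma=\sum_u\sigma_uX_u$,
so it sends a certificate for $X$ to one for $X_\sigma$. If $Y$ is $X$ with a ket tag, then for uniformly random signs
\[ Y^\dagger Y=\sum_uX_u^\dagger X_u=\E_\sigma X_\sigma^\dagger X_\sigma\,. \]
Averaging the certificates proves the claim for ket tags. For bra tags, take adjoints.
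\end{proof}

Let $X=A[L,R]$ and pass to its Hermitian dilation
\[ T=\begin{pmatrix}0&X\\X^\dagger&0\end{pmatrix}=\sum_sB_s\gamma_s\,,\qquad a=\ex(T)=\ex_A(L,R)\,. \]
With a ket tag at $f$, the polynomial $X$ becomes $\pm U\cdot A[L+f,R]$, where $U=\sum_u\ket u\bra u\gamma_u$ is unitary.
A bra tag gives $A[L,R+f]$ in the same way. Let $b$ be any real number at least as large as the right-hand side of
Theorem~\ref{thm:odd}. Then $T$ with one tag has exponent at most $b$. By Lemma~\ref{lem:tag}, so does $T$ with any fixed
positive number of tags. We must show that $a\le b$. Suppose instead that $g=a-b>0$.

\begin{definition}[Tie]
Consider sequences $(s^1,\dots,s^p)$. A \emph{tie} is a constraint $s^i_f=s^j_f$ with $i<j$ and $f\in F$. It \emph{involves}
the places $i$ and $j$. For a set $G$ of ties, let
\[ P(G)=\sum_{(s^1,\dots,s^p)\text{ satisfying }G}B_{s^1}\cdots B_{s^p}\ \gamma_{s^1}\cdots\gamma_{s^p}\,. \]
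\end{definition}

In particular $P(\emptyset)=T^p$. Each place involved in a tie lowers the exponent.

\begin{lemma}\label{lem:ties}
If $G$ involves $v$ places, then $\ex(P(G))\le pa-vg$.
\end{lemma}

\begin{proof}
Give each tie its own register. Form $U_i$ from $T$ by adding a bra tag for each tie from $i$ to a later place and a ket
tag for each tie from $i$ to an earlier place. Let $U_i$ act as the identity on the registers of ties that pass over $i$.
In the product $U_1\cdots U_p$, each tie contributes the factor $\langle s^i_f|s^j_f\rangle$, so the product is $P(G)$.
The exponent of $U_i$ is at most $b$ if $i$ is involved in a tie, and it is $a$ otherwise.
\end{proof}

\subsection{Rotating the Trace}

Let $p$ be even and $d$ odd. We move the first $k$ places to the end. The trace of the matrix factors is unchanged.
Since the index sets are disjoint, \eqref{eq:comm} reads
\[ \gamma_s\gamma_{s'}=-\prod_{f\in F}\big(1-2\cdot\mathbf 1[s_f=s'_f]\big)\,\gamma_{s'}\gamma_s\,. \]
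Apply this to every pair of places $i\le k<j$ and expand the product. This gives
\begin{equation}\label{eq:rotate}
\Tr P(G)=(-1)^{k(p-k)}\sum_{G'}(-2)^{|G'|}\,\Tr P\big((G\cup G')^{(k)}\big)\,.
\end{equation}
Here $G'$ ranges over all sets of ties between $\{1,\dots,k\}$ and $\{k+1,\dots,p\}$, and the superscript $(k)$ relabels
the places after the rotation. Take $G=\emptyset$ and $k=1$. The term $G'=\emptyset$ on the right is then $-\Tr T^p$, so
\begin{equation}\label{eq:vanish}
2\Tr T^p=-\sum_{G'\ne\emptyset}(-2)^{|G'|}\,\Tr P\big((G')^{(1)}\big)\,.
\end{equation}
Thus every term of $\Tr T^p$ carries a tie.

This does not yet finish the proof, because passing between a matrix and its trace loses a power of the dimension.
We control the loss by comparing traces of different powers. Let $T$ have dimension at most $n^M$.
For $\ell$ a power of $2$, define
\[ w(\ell)=\ex(\Tr T^{2\ell})-2\ell a\,. \]

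\begin{claim}\label{claim:trace}
We have $-4M\le w(\ell)<\infty$. For every family $Y$ of the same dimension as $T$,
\[ \ex(\Tr Y)\le\ex(Y)+2M\qquad\text{and}\qquad\ex\big(\Tr(T^\ell YT^\ell)\big)\le\ex(Y)+2\ell a+w(\ell)\,. \]
\end{claim}

\begin{proof}
The bound on $\Tr Y$ is Lemma~\ref{lem:calculus}(c), applied to the diagonal entries.
Let $Q$ be the single column obtained by stacking the columns of $T^\ell$. Then $Q^\dagger Q=\Tr T^{2\ell}$, so
$2\ex(Q)=2\ell a+w(\ell)$. The second bound follows from $\Tr(T^\ell YT^\ell)=Q^\dagger(I\otimes Y)Q$.
Finally, $T^\ell$ is a sum of at most $n^M$ matrices, each of which has one block of $Q$ as its only nonzero column.
Hence $\ell a=\ex(T^\ell)\le\ex(Q)+2M$, which says that $w(\ell)\ge-4M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Choose an integer $h$ with $hg>6M$, and let $K=dh^2$. Given a power of two $\ell$, choose a power of two
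$\ell'\ge K(2\ell+1)$ and let $p=2\ell'$. We claim that every nonempty set $G$ of ties on $p$ places satisfies
\begin{equation}\label{eq:induct}
\ex(\Tr P(G))\le pa+\beta\,,\qquad\text{where }\beta=\max\{w(\ell)-2g,\ 2M-hg\}\,.
\end{equation}
We use downward induction on $|G|$. If $|G|\ge K$, then $G$ involves at least $h$ places.
Lemma~\ref{lem:ties} and Claim~\ref{claim:trace} give the bound $pa-hg+2M$.

Let $1\le|G|<K$. Then $G$ involves at least $2$ and at most $2K$ places. The other places number at least $4K\ell$ and form
at most $2K$ cyclic intervals, so one interval has length at least $2\ell$. Choose the rotation $k$ so that $G^{(k)}$
involves none of the first $\ell$ places and none of the last $\ell$. Then $P(G^{(k)})=T^\ell YT^\ell$, where
$\ex(Y)\le(p-2\ell)a-2g$ by Lemma~\ref{lem:ties}. Claim~\ref{claim:trace} gives
\[ \ex\big(\Tr P(G^{(k)})\big)\le pa+w(\ell)-2g\,. \]
By \eqref{eq:rotate}, $\Tr P(G)$ is a fixed linear combination of $\Tr P(G^{(k)})$ and of traces with more than $|G|$ ties.
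This proves \eqref{eq:induct}.

Now \eqref{eq:vanish} gives $w(\ell')\le\beta$. Since $2M-hg<-4M\le w(\ell')$, we conclude that $w(\ell')\le w(\ell)-2g$.
Repeating this step, starting from $\ell=1$, drives $w$ below $-4M$. This contradicts Claim~\ref{claim:trace}.
\end{proof}

\section{Strong Refutation from the Flattening Game}\label{sec:game}

\subsection{Rules}

Besides Theorem~\ref{thm:odd}, we use two elementary bounds.

\begin{lemma}\label{lem:rules}
Consider a family of partite tensors and a position $(L,R)$.
\begin{enumerate}[(a)]
\item (Paid move.) For a live leg $f$, we have $\ex_A(L,R)\le1+\ex_A(L+f,R)$. The cost $1$ can be replaced by $c$ if each
value of $s_L$ occurs with at most $n^c$ values of $s_f$ in the support of $A$. The same holds for moving $f$ to $R$.
\item (Schur test.) If the $L$-mass is at most $n^{\alpha+o(1)}$ and the $R$-mass is at most $n^{\beta+o(1)}$, then
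$\ex_A(L,R)\le\alpha+\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $U=\sum\ket x\bra{x,u}\gamma_u$, summed over the values $(x,u)$ of $(s_L,s_f)$ that occur in the support.
Then $A[L,R]=\pm U\cdot A[L+f,R]$, and $UU^\dagger$ is a scalar diagonal matrix with entries at most $n^c$.

For (b), write $A[L,R]=U^\dagger V$, where
\[ U=\sum_s|A(s)|^{1/2}\ket s\bra{s_L}\,,\qquad V=\sum_s\operatorname{sgn}(A(s))\,|A(s)|^{1/2}\ket s\bra{s_R}\,\gamma_{s_F}\,. \]
Both $U^\dagger U$ and $V^\dagger V$ are scalar diagonal matrices, bounded by the $L$-mass and the $R$-mass respectively.
\end{proof}

We read these bounds as a game. When the number of live legs is even, we move a leg of our choice and pay for it.
When it is odd, an adversary moves any live leg to either side at no cost. We may stop whenever we have a bound for the
current position. By induction, the initial exponent is at most the worst case, over the adversary's moves, of our total
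payment plus the final bound.

\subsection{One Tensor}

\begin{lemma}\label{lem:one}
For the family of $\mu$-regular tensors, every position with an odd number of live legs satisfies
$\ex_J(L,R)\le(\mu-k)^+$, where $k=\min(|L|,|R|)$. When $\mu=q$, condition (R1) is not needed.
\end{lemma}

\begin{proof}
We use induction on the number of live legs. After the adversary's move, we may assume by symmetry that $|L|\ge k+1$ and
$|R|\ge k$. If no live leg remains, apply (R2). If $k+1\ge\mu$, apply the Schur test with (R1), which gives $0+(\mu-k)^+$.
Otherwise pay $1$ to move a leg to $R$. Both sides now have at least $k+1$ legs, so by induction the total is at most
$1+(\mu-k-1)$. When $\mu=q$ the second case does not arise, because $k\le(q-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Color $[n]$ at random with $q$ colors. Then $H$ is a constant multiple of the average of $J'[\emptyset,\emptyset]$, where
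$J'$ is the partite restriction of $J$. Flattenings of $J'$ are submatrices of flattenings of $J$, so $J'$ satisfies (R2)
with $\mu=q$. For odd $q$, Lemma~\ref{lem:one} gives the exponent $q$. For even $q$, we first make one paid move and obtain $q+1$.
\end{proof}

\subsection{Two Tensors}

We now play on a contraction. Our strategy advances the two tensors at the same pace, so that they reach the range of the
Schur test together. If the adversary unbalances them in opposite directions, we cut the contraction and apply
Lemma~\ref{lem:one} to each half.

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $d=q-r=|F_1|=|F_2|$, which is even, and let $\tau=2\mu-2$. For the current position, put
\[ n_j=|L_j|+|R_j|\,,\qquad\Delta_j=|L_j|-|R_j|\qquad(j=1,2)\,. \]
A round consists of our move followed by the adversary's. After $t$ rounds we have paid $t$, and $n_1+n_2=2t$.

We always move a leg of a tensor with the smaller $n_j$. Hence $n_1,n_2\in\{t-1,t,t+1\}$ after each round.
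Call $(\Delta_1,\Delta_2)$ the \emph{state}. We list states up to exchanging the two tensors and exchanging $L$ with $R$,
since both operations preserve the hypotheses. Whichever tensor we have to move in, we can choose the side so as to make
the transitions
\[ (0,0)\to(1,0)\,,\qquad(1,1)\to(1,0)\,,\qquad(2,0)\to(1,0)\text{ or }(2,-1)\,,\qquad(2,-2)\to(2,-1)\,. \]
The adversary's possible replies are
\[ (1,0)\to(0,0),\,(2,0),\,(1,1),\,(1,-1)\,,\qquad(2,-1)\to(2,0),\,(2,-2),\,(1,-1),\,(3,-1)\,. \]
We stop after the first round in which the state is $(1,-1)$ or $(3,-1)$, or $t=d$, or $t\ge\tau$.
In all cases $t<\tau+1$.

\medskip\noindent\emph{Case 1: the state is $(1,-1)$ or $(3,-1)$.}
Cutting the contraction gives
\[ A[L,R]=\pm\big(J^1[L_1,R_1\cup F_0]\otimes I\big)\big(I\otimes J^2[L_2\cup F_0,R_2]\big)\,. \]
Each $n_j$ is odd, so both factors have an odd number of live legs. Since $r\ge2$, both sides of the $j$-th factor have at
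least $k_j=(n_j+1)/2$ legs. By Lemma~\ref{lem:one}, the total is at most $t+(\mu-k_1)^++(\mu-k_2)^+$.
We have $k_1+k_2=t+1<2\mu$ and $k_j\le(t+2)/2<\mu+\frac12$. So at most one $k_j$ exceeds $\mu$, and it does so by less
than $\frac12$. The total is therefore at most
\[ t+2\mu-(t+1)+\tfrac12=2\mu-\tfrac12\,. \]

In the remaining cases the state is $(0,0)$, $(1,1)$, $(2,0)$ or $(2,-2)$. Thus each of $L$ and $R$ has at least $t-1$ legs,
and each of $L_j$ and $R_j$ has at least $(n_j-2)/2$ legs.

\medskip\noindent\emph{Case 2: $t=d$.}
No leg is live, and $n_1=n_2=t$. Condition (R4) gives
$\phi(L,R)\le\max\{\tau-t+1,\ (\tau-t)^+\}$. The total is at most $\tau+1=2\mu-1$.

\medskip\noindent\emph{Case 3: $\tau\le t<\tau+1$.}
Let $u=\tau+1-t\in(0,1]$, and let $X$ be either side. If $n_j\ge t$, then $|X_j|\ge(\tau-2)/2=\mu-2$.
If $n_j=t-1$, which holds for at most one $j$, then $\mu-2-|X_j|\le u/2$. Hence the sum in the definition of $\rho(X)$ is
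at most $u/2$. The other term, $\tau-|X|$, is at most $u$ for the smaller side and at most $0$ for the larger side.
By (R3) and the Schur test, the total is at most
\[ t+u+\tfrac u2=\tau+1+\tfrac u2\le2\mu-\tfrac12\,.\qedhere \]
\end{proof}

\section{Semirandom Instances}\label{sec:semirandom}

Grouping edges by their codegrees is a familiar step in semirandom refutation; see, for example, \cite{AGK21}.
Here it lets us pay less than $1$ for a move.

\begin{proof}[Proof of Theorem~\ref{thm:semirandom}]
Fix a small $\delta>0$ and a coloring with $q$ colors. Let $E$ be the set of edges that have one vertex of each color,
viewed as tuples. For $s\in E$ and a set $X$ of legs, let $\deg_X(s)$ count the edges of $E$ that agree with $s$ on $X$.
The \emph{type} of $s$ is the vector $(d_X)_X$ of multiples of $\delta$ with
\[ n^{d_X}\le\deg_X(s)<n^{d_X+\delta}\,. \]
There are $O_\delta(1)$ types. Fix a type that occurs, and let $A$ be the tensor of the signs on the edges of that type.
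The numbers $d_X$ are nonincreasing in $X$, and $n^{d_\emptyset}\le m$.

Fix a value of $s_X$ in the support of $A$. Each value of $s_f$ that occurs with it accounts for at least $n^{d_{X+f}}$ of
the fewer than $n^{d_X+\delta}$ edges of $E$ with that value on $X$. By Lemma~\ref{lem:rules}(a), moving $f$ to the side
$X$ therefore costs at most
\[ \min\{1,\ d_X-d_{X+f}+\delta\}\,. \]
By Lemma~\ref{lem:bernstein} below, with probability $1-n^{-\omega(1)}$ every flattening satisfies
$\norm{A[L,R]}^2\le\Lambda n^{\max(d_L,d_R)+\delta}$.

Play the game on the family of all tensors of this type that satisfy these bounds. We send our $q/2$ legs alternately to
$L$ and $R$. At the end, assume by symmetry that $d_L\ge d_R$. Our payments on $R$ total at most $\lceil q/4\rceil$.
Our payments on $L$ telescope to at most $d_\emptyset-d_L+q\delta$, since the adversary's moves can only decrease $d_L$.
Adding the exponent of the flattening gives
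\[ \ex_A(\emptyset,\emptyset)\le d_\emptyset+\lceil q/4\rceil+(q+1)\delta\,. \]
Sum over the types, average over the colorings using Remark~\ref{rem:color}, and take $\delta=\eps/(q+2)$.
This proves the upper bound.

For the converse, let $k=q/2\ge3$. The operators $x_j=\mathrm i\gamma_{2j-1}\gamma_{2j}$ commute and square to $I$.
So a $k$-XOR instance in these variables is a fermionic Hamiltonian of degree $q$.
A random $k$-XOR instance with $\Theta(n^{k/2-\eps})$ constraints has distinct scopes with high probability.
Also with high probability, it has a pseudo-expectation of degree $n^{\Omega(\eps)}$ that satisfies every constraint
\cite{Gri01,Sch08,KMOW17}. Extend this functional by zero on all monomials that are not products of the $x_j$.

We check that the extension is nonnegative on squares of low degree. Write a polynomial as $z=\sum_c\gamma_c\,z_c(x)$, where
$c$ ranges over the sets of odd indices. For $c\ne c'$, every monomial of $(\gamma_cz_c)^\dagger\gamma_{c'}z_{c'}$ has value
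zero. So $z^\dagger z$ has the same value as $\sum_c|z_c(x)|^2$, which is nonnegative.
The extension gives $H$ the value $m$. Fixing a typical hypergraph completes the proof.
\end{proof}

\section{Concentration}\label{sec:conc}

\begin{lemma}[Matrix Bernstein Inequality, {\cite[Theorem~1.6]{Tro12}}]\label{lem:bernstein}
Let $Z_i$ be independent mean-zero $d_1\times d_2$ matrices with $\norm{Z_i}\le B$. Let $v$ be the larger of
$\norm{\sum_i\E Z_iZ_i^\dagger}$ and $\norm{\sum_i\E Z_i^\dagger Z_i}$. Then
\[ \Pr\Big[\Big\lVert\sum_iZ_i\Big\rVert\ge y\Big]\le(d_1+d_2)\exp\Big(-\frac{y^2/2}{v+By/3}\Big)\,. \]
\end{lemma}

In dimension $n^{O(1)}$, the sum thus has norm at most $(\sqrt v+B)\log^2n$ with probability $1-n^{-\omega(1)}$.
With the same probability, a sum of independent variables in $[0,B]$ with total mean $\nu$ is $O((\nu+B)\log^2n)$.

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
The entries of $J^1$ and $J^2$ correspond to distinct $q$-sets, so they are independent and symmetric.
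Their first and second absolute moments are $O(n^{\mu-q})$. Replace every entry larger than $\log n$ in absolute value by
zero. With probability $1-n^{-\omega(1)}$ this changes nothing. All the bounds below also hold with probability
$1-n^{-\omega(1)}$, so we may take a union bound over the $n^{O(1)}$ choices of legs and values.

A sum in (R1) has mean $O(n^{\mu-|X|})$, and a flattening in (R2) has $v=O(n^{\mu-\min(|L|,|R|)})$. In both cases
$B=\log n$. This proves (R1) with the factor $O(\log^3n)$ and (R2) with the factor $O(\log^6n)$.

For a fixed value $a$ of the shared legs, let $J^j_a$ be the slice $J^j(a,\cdot)$. It has $q-r$ legs. The same argument gives
(R1) and (R2) for every slice with $\mu-r$ in place of $\mu$, and hence with $\mu-2$ in place of $\mu$.
Replace any slice that violates these bounds by zero. Again this changes nothing with probability $1-n^{-\omega(1)}$.
It preserves independence across slices and the symmetry of each slice under negation, and it does not increase the means
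and variances below. Now $A=\sum_aJ^1_a\otimes J^2_a$ is a sum of independent terms.

For (R3), fix a value on $X$. The corresponding sum of $|A|$ is at most a sum over $a$ of independent nonnegative variables.
Their total mean is
\[ O\big(n^r\cdot n^{2(q-r)-|X|}\cdot n^{2(\mu-q)}\big)=O\big(n^{2\mu-r-|X|}\big)\,, \]
and each is $O(\log^6n)\cdot n^{\sum_j(\mu-2-|X_j|)^+}$. Since $r\ge2$, this gives (R3).

For (R4), let $Z_a=J^1_a[L_1,R_1]\otimes J^2_a[L_2,R_2]$. The slice bounds give
\[ \norm{Z_a}^2=O(\log^{12}n)\cdot n^{\sum_j(\mu-2-\min(|L_j|,|R_j|))^+}\,. \]
Before the slices are modified, $\sum_a\E Z_aZ_a^\dagger$ is diagonal, with entries $O(n^{r+|R|+2(\mu-q)})=O(n^{2\mu-r-|L|})$.
The modification only decreases it in the semidefinite order. The same holds for $\sum_a\E Z_a^\dagger Z_a$, with $L$ and $R$
exchanged. Lemma~\ref{lem:bernstein} now gives (R4).
\end{proof}

\appendix
\section{Deferred Lemmas}\label{app}

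\begin{proof}[Proof of Lemma~\ref{lem:calculus}]
Sums of squares are closed under addition, by stacking rows. They are also closed under $Z\mapsto Y^\dagger ZY$, which raises
the degree by at most $2\deg Y$. Every positive semidefinite scalar matrix is a square.

For (b), products and adjoints are covered by the identities
\begin{align*}
\lambda^2\nu^2-Y^\dagger X^\dagger XY&=Y^\dagger(\lambda^2-X^\dagger X)Y+\lambda^2(\nu^2-Y^\dagger Y)\,,\\
\lambda^2(\lambda^2-XX^\dagger)&=(\lambda^2-XX^\dagger)^2+X(\lambda^2-X^\dagger X)X^\dagger\,.
\end{align*}
Certificates pass to direct sums and to tensor products with $I$. They pass back by compressing to a block.

For (c), let $\bar X=\sum_ip_iX_i$ be a convex combination. Then
\[ \sum_ip_iX_i^\dagger X_i-\bar X^\dagger\bar X=\sum_ip_i(X_i-\bar X)^\dagger(X_i-\bar X)\,. \]
A sum of $N$ terms is $N$ times an average.

For (a), the statement about scalar matrices is immediate. Every member of a family is a sum of $n^{O(1)}$ terms, each a
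unitary monomial times a scalar matrix of norm $n^{O(1)}$. So finiteness follows from (c).

For (d), part (b) gives $\ex(X^\dagger X)\le2\ex(X)$. Conversely, \eqref{eq:sqrt} turns a certificate for
$(X^\dagger X)^2\preceq\lambda^2$ into one for $X^\dagger X\preceq\lambda$.
\end{proof}

\end{document}
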